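\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\met}{\mathcal{MET}}
\newcommand{\moo}{\mathcal{MET}^{\,sec\,\leq\,0}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}

\title{Twists along Linked Spheres and the Space of Nonpositively Curved Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Farrell and Ontaneda proved that the nonpositively curved metrics on a closed high-dimensional manifold with hyperbolic fundamental group, if there are any, form a space with infinitely many components and with infinitely generated homotopy groups. We give a short elementary proof, valid in every dimension $n\geq 7$.
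\end{abstract}

\bigskip
\noindent{\bf\Large Section 0. Introduction.}\bigskip

Throughout, $M$ is a closed connected smooth $n$-manifold and $\moo(M)$ is the set of its Riemannian metrics of nonpositive sectional curvature, with the $C^\infty$ topology. The diffeomorphism group acts on this space, so each $g\in\moo(M)$ has an orbit map
$$\Lambda_g:DIFF(M)\ra\moo(M),\qquad \Lambda_g(\phi)=\phi_*g.$$
In \cite{FO10} Farrell and Ontaneda used the orbit map to find infinitely many path components, and infinitely generated torsion in homotopy groups, in spaces of negatively curved metrics. In \cite{FO15} they carried these results over to $\moo(M)$ when $\pi_1M$ is word hyperbolic. We give a new proof of the theorem of \cite{FO15}, in the following form. Here $(\Z_p)^\infty$ is the direct sum of countably many cyclic groups of order $p$.\medskip

\noindent{\bf Main Theorem.} {\it Suppose that $n\geq 7$, that $\pi_1M$ is hyperbolic, and that $g\in\moo(M)$. Then
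\begin{enumerate}
\item[(i)] $\moo(M)$ has infinitely many connected components;
\item[(ii)] $\pi_1(\moo(M),g)$ has a subgroup isomorphic to $(\Z_2)^\infty$;
\item[(iii)] for every odd prime $p$, $\pi_{2p-4}(\moo(M),g)$ has a subgroup isomorphic to $(\Z_p)^\infty$.
\end{enumerate}}

\noindent{\bf Remarks.}

\noindent{\bf 1.} In \cite{FO15} the three parts require $n\geq 10$, $n\geq 12$ and $n>6p-5$, respectively.

\noindent{\bf 2.} The components and subgroups that we find survive in the larger space of metrics without conjugate points. See the remark in Section 1C.\medskip

All three parts come from one statement, in which $\Sigma$ denotes suspension.\medskip

\noindent{\bf Theorem 1.} {\it Let $M$ and $g$ be as in the Main Theorem and let $k\geq 0$. There is a homomorphism
$$\Theta_k:\bigoplus_{i=1}^{\infty}\pi_{k+4}(\bS^3)\ra\pi_k(DIFF(M))$$
with the following property: if $\Lambda_g$ sends $\Theta_k(\xi_1,\xi_2,\dots)$ to the trivial class, then $\Sigma^{n-4}\xi_i=0$ in $\pi_{k+n}(\bS^{n-1})$ for every $i$. For $k=0$ it is enough that the image lie in the connected component of $g$.}\medskip

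Since the orbit map preserves curvature bounds, we also recover the corollary of \cite{FO15}.\medskip

\noindent{\bf Corollary.} {\it Let $M$ be as above, and suppose that the space $\met^{sec\in J}(M)$ of metrics with curvatures in $J\subset(-\infty,0]$ contains a metric $g$. Then the components and subgroups in the Main Theorem can be chosen to come from $\met^{sec\in J}(M)$. In particular the inclusion of this space in $\moo(M)$ is not null-homotopic.}\medskip

The proof in \cite{FO15} follows closed geodesics, and the rays normal to them, through a family of metrics. In nonpositive curvature the closed geodesics need not vary continuously and the rays need not diverge. This leads to cellular discs, shape theory and the approximation of cell-like maps by homeomorphisms. The diffeomorphisms are supplied by pseudoisotopy theory and Waldhausen's $K$-theory, which also impose the bounds on $n$.

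We need none of these tools, and we use no result of \cite{FO10} or \cite{FO15}. Our geometric input is a consequence of the triangle inequality: for a deck transformation $\gamma\neq 1$, {\it the geodesic from $\gamma x$ to $\gamma^2x$ does not pass through $x$.} This segment does depend continuously on the metric. So a null-homotopy through metrics shows that a certain map to $\R^n$ can be deformed off the origin. Our diffeomorphisms are given by a formula: they multiply by unit quaternions near a chain of linked submanifolds. For them the obstruction to deforming off the origin is computed by finding one transverse point.

Several ideas have earlier sources. Placing a diffeomorphism in a tube around a loop, and studying it in the corresponding cyclic cover, is the strategy of \cite{FO10}. Explicit diffeomorphisms of solid tori go back to Farrell (see \cite{Hat}). The closest relatives of our twists are the Hopf-linked barbell maps of Budney and Gabai \cite{BG}, who also detect barbell maps, in solid tori and in hyperbolic manifolds, by configuration spaces and linking numbers. Bustamante and Randal-Williams \cite{BR} obtained the $p$-torsion for even-dimensional solid tori without pseudoisotopy theory, in a range of degrees. Our obstruction records when a loop runs through its own base point, and in this it resembles the loop coproduct, whose relation to Whitehead torsion is studied in \cite{Naef} and \cite{KP}. Rational classes in the space of metrics without conjugate points were found by Bustamante, Farrell and Jiang \cite{BFJ}.

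Section 1 defines the obstruction, computes it for the twists, and shows when it must vanish. Section 2 places the twists in $M$ and compares the two answers.

\bigskip\bigskip
\noindent{\bf\Large Section 1. Preliminaries.}\bigskip

\noindent{\bf\large A. An Obstruction to Removing Zeros.}\medskip

Fix $n\geq 7$ and $k\geq 0$. Let $I=[0,1]$ and
$$P=\D^k\times I\times\R^{n-1}\times I,\qquad\mbox{with coordinates }(u,r,z,t).$$
Thus $\p P$ is the set where $u\in\p\D^k$, or $r\in\{0,1\}$, or $t\in\{0,1\}$. (For $k=0$ the set $\p\D^k$ is empty.) A continuous map $F:P\ra\R^n$ is {\it admissible} if it has no zeros on $\p P$ and, for some $\rho$, no zeros with $|z|\geq\rho$. A homotopy is admissible if all its stages are, with one $\rho$.

The subset $P_\rho=\{|z|\leq\rho\}$ is a $(k+n+1)$-cell. The restriction of $F/|F|$ to its boundary defines a class
$$o(F)\in\pi_{k+n}(\bS^{n-1}).$$
This class does not depend on $\rho$, is unchanged by admissible homotopies, and is zero if $F$ has no zeros.

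\bigskip
\noindent{\bf\large B. Twists along a Chain.}\medskip

Write the points of $\R^n=\R\times\R^3\times\R^3\times\R^{n-7}$ as $(s,z)=(s,v,v',w)$, and regard $a=s+v$ as a quaternion. The group $O(4)$ acts on $\R^n$ through the coordinate $a$. It contains the group $\bS^3$ of unit quaternions, acting by left multiplication, and the reflection $(s,z)^*=(-s,z)$.

Choose an increasing diffeomorphism $\tau$ of $\R$ with $\tau(s)>s$ for all $s$ and $\tau(s)=2s+3$ for $s\geq-2$. Put
$$T(s,v,v',w)=(\tau(s),\,v',\,\pm v,\,2w).$$
The quotient $\R^n/T$ is a vector bundle of rank $n-1$ over the circle $\R/\tau$. It is orientable for one choice of sign and nonorientable for the other. What follows holds for both. Let
$$Z=\{\,v'=0,\ \ (|a|-1)^2+|w|^2=1/16\,\}\ \cong\ \bS^3\times\bS^{n-7}.$$
On $Z$ we have $|s|\leq 5/4$. Also $Z\cap TZ=\emptyset$. Indeed, if a point and its image under $T$ both lie in $Z$, then $v=v'=0$ and
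$$(|s|-1)^2+|w|^2=1/16=4(s+1)^2+4|w|^2.$$
The second equation gives $s<0$, and then it contradicts the first.

The gradients of the four defining functions of $Z$ form an $O(4)$-invariant normal framing. It gives a tubular neighborhood $U=Z\times\D^4$ on which $O(4)$ acts through the first factor. We take $U$ so thin that $U\cap TU=\emptyset$ and $U$ lies in the slab $B=\{|s|<3/2\}$. Note that
\begin{equation}\label{slabs}
T^jB\subset\{s<0\}\ \ (j\leq-1),\qquad TB=\{0<s<6\},\qquad T^jB\subset\{s>3\}\ \ (j\geq 2).
\end{equation}
Hence the sets $T^jU$, $j\in\Z$, are pairwise disjoint. Let $N\subset\R^n$ be the preimage of a closed disc subbundle of $\R^n/T$, large enough to contain the convex hull of $U$ in its interior.

Let $\cG$ be the group of smooth maps $\D^4\ra\bS^3$ that equal $1$ outside the disc of radius $1/2$. Then $\pi_k(\cG)=\pi_{k+4}(\bS^3)$. The {\it twist} by $f\in\cG$ is given on $U$ by
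$$(\zeta,\nu)\mapsto(f(\nu)\,\zeta,\ \nu),\qquad \zeta\in Z,\ \nu\in\D^4.$$
It is extended to the sets $T^jU$ so as to commute with $T$, and by the identity elsewhere. This defines a continuous homomorphism from $\cG$ to the group of diffeomorphisms of $N/T$ that are the identity near the boundary.

Now represent a class $\xi\in\pi_{k+4}(\bS^3)$ by a smooth map $f:\D^k\times\D^4\ra\bS^3$ such that $f(u,\cdot)\in\cG$ for all $u$, $f(u,\cdot)=1$ for $u\in\p\D^k$, and $-1$ is a regular value. Let $\theta_u$ be the twist by $f(u,\cdot)$. For $r\in I$ put
$$\theta_{u,r}(x)=(1-r)x+r\,\theta_u(x),\qquad x\in U,$$
and extend to $\R^n$ in the same way as before. The maps $\theta_{u,r}$ form a homotopy from the identity to $\theta_u$, constant for $u\in\p\D^k$. They commute with $T$, send $N$ into $N$, fix every point outside $N$, and send $T^jU$ into $T^jB$.\medskip

\noindent{\bf Proposition 1.1.} {\it Let $c:\R^{n-1}\times I\ra\R^n$ be continuous, and suppose that each $c(z,\cdot)$ is a path from $T(0,z)$ to $T^2(0,z)$ that misses $(0,z)$. Then
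$$F(u,r,z,t)=\theta_{u,r}(c(z,t))-\theta_{u,r}(0,z)$$
is admissible, and $o(F)=\pm\Sigma^{n-4}\xi$.}\medskip

\noindent{\bf Proof.} {\it Step 1: we may choose the paths.} Consider all pairs of continuous maps $x,y:\R^{n-1}\times I\ra\R^n$ such that
\begin{itemize}
\item $x(z,t)\neq y(z,t)$ and $x(z,t)\in[-2,0]\times\{z\}$ for all $(z,t)$;
\item $x(z,t)=(0,z)$ and $y(z,t)=T^{1+t}(0,z)$ for $t=0,1$.
\end{itemize}
For such a pair put $F=\theta_{u,r}(y)-\theta_{u,r}(x)$. The map in the statement is of this form. A zero of $F$ requires $x\in N$, which bounds $|z|$ independently of the pair. There is no zero with $u\in\p\D^k$ or $r\in\{0,1\}$, since $\theta_{u,r}$ is then injective. There is none with $t\in\{0,1\}$, since $\theta_{u,r}$ commutes with $T$, and $T$, $T^2$ have no fixed points. So $F$ is admissible.

Any two pairs are homotopic through pairs. Indeed, we can interpolate $x$ linearly, and the map $y-x$ to $\R^n\setminus\{0\}$ is unique up to homotopy relative to $t=0,1$, because $\R^{n-1}$ is contractible and $\R^n\setminus\{0\}$ is simply connected. Hence $o(F)$ is the same for all pairs. We use the pair given for $t\leq 1/2$ by
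$$x=b^*,\qquad y=Tb,\qquad\mbox{where }b=(4t,z),$$
and for $t\geq 1/2$ by moving $x$ and $y$ affinely to their prescribed values at $t=1$.\smallskip

{\it Step 2: only one region matters.} Let $Z^+=Z\cap\{s\geq0\}$. Since $^*$ acts on $U$ through $Z$, we have $U\cap\{s\geq 0\}=Z^+\times\D^4$. Take $\rho$ large and let
$$W=\{\,r=1,\ t\leq 1/2,\ b\in U\,\}\ \cong\ \D^k\times Z^+\times\D^4,$$
a subset of $\p P_\rho$. We claim that the first coordinate $s(F)$ is positive on $\p P_\rho\setminus W$.

If $t\geq 1/2$, then $s(x)\leq 0$ and $s(y)\geq 7$. By (\ref{slabs}), $s(\theta_{u,r}x)<3/2$ and $s(\theta_{u,r}y)>3$, so $s(F)>0$. If $t\leq 1/2$, then
$$F=T\theta_{u,r}(b)-\theta_{u,r}(b^*).$$
When $b\notin U$ we also have $b^*\notin U$, so $s(\theta_{u,r}b)\geq 0\geq s(\theta_{u,r}b^*)$ by (\ref{slabs}), and $s(F)>0$. This covers $|z|=\rho$. Finally, $s(F)>0$ follows from $\tau(s)>s$ when $\theta_{u,r}$ is the identity, and when $t=0$, where $b=b^*$. The claim follows.

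On $W$, write $b=(\zeta,\nu)$ and $q=f(u,\nu)$. Then $F$ is the stage $\lambda=1$ of the homotopy
$$T(q\zeta,\lambda\nu)-(q\zeta^*,\lambda\nu),\qquad\lambda\in I.$$
This never vanishes, because $TU\cap U=\emptyset$. On $\p W$ either $q=1$ or $\zeta=\zeta^*$, so there its first coordinate is positive. The homotopy therefore extends over the rest of $\p P_\rho$ with values in the half-space $\{s>0\}$. Thus $o(F)$ is represented by a map that has positive first coordinate outside $W$, and on $W$ equals $K(f(u,\nu),\zeta)$, where
$$K:\bS^3\times Z^+\ra\R^n\setminus\{0\},\qquad K(q,\zeta)=T(q\zeta)-q\zeta^*.$$

{\it Step 3: one transverse point.} For $\zeta=(a,0,w)$ we have $\zeta^*=(-\bar a,0,w)$, so
$$K(q,\zeta)=\big(\,3+2\re(qa)+\re(q\bar a),\ \ \im(q\bar a),\ \ \pm\im(qa),\ \ w\,\big).$$
Suppose this lies on the negative $s$-axis. Then $w=0$, so $|a|$ is $3/4$ or $5/4$, and each of $qa$, $q\bar a$ equals $\pm|a|$. The first coordinate is negative only if $qa=q\bar a=-5/4$. As $\re a\geq 0$, this means that $q=-1$ and that $\zeta$ is the point $\zeta_0$ with $a=5/4$, $w=0$.

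Near $(-1,\zeta_0)$ the functions $(\im q,\im a,w)$ are coordinates on $\bS^3\times Z$. In them the derivative of the last $n-1$ components of $K$ is
$$(\dot q,\dot a,\dot w)\mapsto\big(\,\tfrac54\dot q+\dot a,\ \ \pm(\tfrac54\dot q-\dot a),\ \ \dot w\,\big),$$
which is invertible. So $K/|K|$ takes the value $(-1,0,\dots,0)$ exactly once, and is a local diffeomorphism there.

Consequently, for our representative of $o(F)$, the preimage of this value is the submanifold $f^{-1}(-1)\subset\D^k\times\D^4$, placed at $\zeta=\zeta_0$. Up to a constant linear isomorphism, its framing is the one induced by $f$ together with a fixed basis of the $(n-4)$-dimensional space $T_{\zeta_0}Z$. Under Pontryagin's correspondence between homotopy classes and framed submanifolds \cite[\S7]{Mil}, this is $\pm\Sigma^{n-4}\xi$.\eop

\medskip
\noindent{\bf\large C. The Geodesic from $\gamma x$ to $\gamma^2x$.}\medskip

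Let $M$ and $g$ be as in the Main Theorem. Let $X$ be the universal cover of $M$ and $\Gamma=\pi_1M$ its deck group. A metric on $M$ and its lift have the same name. Unless we say otherwise, distances $d$ and segments $[x,y]$ in $X$ refer to $g$. The group $\Gamma$ is torsion-free and not cyclic, since $M$ is closed and aspherical. We use four standard facts.\medskip

\noindent{\bf Fact 1} \cite[II.2]{BH}. {\it The closed $R$-neighborhood of a segment in $X$ is convex.}\smallskip

\noindent{\bf Fact 2} (Morse lemma, \cite[III.H.1.7]{BH}). {\it For each $L$ there is an $R$ such that every $L$-bi-Lipschitz path in $X$ stays within $R$ of the segment joining its endpoints.}\smallskip

\noindent{\bf Fact 3} \cite[III.$\Gamma$.3.10]{BH}. {\it The centralizer of a nontrivial element of $\Gamma$ is virtually cyclic, hence infinite cyclic.}\smallskip

\noindent{\bf Fact 4} (see \cite{CK}). {\it $\Gamma$ has infinitely many conjugacy classes of maximal cyclic subgroups.}\medskip

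Let $\langle\gamma\rangle$ be a maximal cyclic subgroup. By Fact 3 it is the centralizer of each of its nontrivial elements, so it meets every other maximal cyclic subgroup trivially. It is also its own normalizer: if $\delta\neq1$ normalizes it, then $\delta^2$ is a nontrivial element of $\langle\gamma\rangle$, and $\delta$ commutes with $\delta^2$.

Put $Q=X/\langle\gamma\rangle$ and $\sigma(x)=[\gamma x,\gamma^2x]$. For $g'\in\moo(M)$ let $c_{g'}(x,t)$, $t\in I$, be the constant speed $g'$-geodesic from $\gamma x$ to $\gamma^2x$. It is unique and minimizing, and it is continuous in $(g',x,t)$.\medskip

\noindent{\bf Lemma 1.2.} {\it (a) $c_{g'}(x,t)\neq x$ for all $g'$, $x$, $t$.

\noindent(b) For every $R$, the set of $x\in X$ with $d(x,\sigma(x))\leq R$ has compact image in $Q$.}\medskip

\noindent{\bf Proof.} Let $d'$ be the distance of $g'$ and let $y=c_{g'}(x,t)$. Since $\gamma$ is an isometry,
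$$d'(y,\gamma^2x)=d'(\gamma x,\gamma^2x)-d'(\gamma x,y)=d'(\gamma x,x)-d'(\gamma x,y)\leq d'(x,y).$$
Hence $2d'(x,y)\geq d'(x,\gamma^2x)>0$, which gives (a).

Taking $g'=g$, we see that every $x$ in the closed set of (b) satisfies $d(x,\gamma^2x)\leq 2R$. Write $x=\delta x_0$, with $\delta\in\Gamma$ and $x_0$ in a fixed compact set. Then $\delta^{-1}\gamma^2\delta$ moves $x_0$ by at most $2R$, so it belongs to a fixed finite set. The centralizer of $\gamma^2$ is $\langle\gamma\rangle$, so there are only finitely many possibilities for the coset $\langle\gamma\rangle\delta$. This gives (b).\eop

A {\it detour} is a continuous map $c:X\times I\ra X$ such that each $c(x,\cdot)$ is a path from $\gamma x$ to $\gamma^2x$ that misses $x$ and stays within $R$ of $\sigma(x)$, for some $R$ independent of $x$. A {\it family} of detours is required to be jointly continuous and to have one $R$.\medskip

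\noindent{\bf Lemma 1.3.} {\it If $g'$ ranges over a compact subset of $\moo(M)$, the maps $c_{g'}$ form a family of detours. If $g'$ lies in the connected component of $g$, then $c_g$ and $c_{g'}$ are joined by a one-parameter family of detours.}\medskip

\noindent{\bf Proof.} If $L^{-2}g\leq g'\leq L^2g$, then unit speed $g'$-geodesics are $L$-bi-Lipschitz for $d$. So Fact 2 and Lemma 1.2(a) show that $c_{g'}$ is a detour, with $R$ depending only on $L$. This gives the first statement.

Being joined by a one-parameter family is an equivalence relation. For the second statement it is therefore enough to join $c_{g'}$ to $c_{g''}$ for all $g''$ near $g'$. One $R$ serves for all such $g''$. Move $c_{g'}(x,t)$ to $c_{g''}(x,t)$ along the $g$-segment between them. By Fact 1 this segment stays within $R$ of $\sigma(x)$, so it misses $x$ when $d(x,\sigma(x))>R$. The remaining $x$ form a compact set modulo $\gamma$, by Lemma 1.2(b). For these the segment misses $x$ by continuity, once $g''$ is close enough to $g'$.\eop

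Suppose now that $X$ has been identified with $\R^n$ by a diffeomorphism under which $\gamma=T$. Let $\phi_u$, $u\in\D^k$, be a continuous family of diffeomorphisms of $X$ that commute with $\Gamma$, with $\phi_u=1_X$ for $u\in\p\D^k$. Let $h_{u,r}:X\ra X$ be a continuous family of maps such that
\begin{enumerate}
\item[{\bf(a)}] $h_{u,1}=\phi_u$, and $h_{u,r}=1_X$ if $r=0$ or $u\in\p\D^k$;
\item[{\bf(b)}] $h_{u,r}$ commutes with $\gamma$ and moves points by at most a constant $C$.
\end{enumerate}

\noindent{\bf Proposition 1.4.} {\it Assume that $u\mapsto(\phi_u)_*g$ is trivial in $\pi_k(\moo(M),g)$, or, for $k=0$, just that $\phi_*g$ lies in the connected component of $g$. Then
$$F(u,r,z,t)=h_{u,r}(c_g(x,t))-h_{u,r}(x),\qquad x=(0,z),$$
is admissible, and $o(F)=0$.}\medskip

\noindent{\bf Proof.} By Lemma 1.3 there is a family of detours $c_{u,r}$, with some constant $R$, such that $c_{u,1}=c_{(\phi_u)_*g}$, and $c_{u,r}=c_g$ if $r=0$ or $u\in\p\D^k$. Put
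$$x'=h_{u,r}(x),\qquad y_0=h_{u,r}(c_g(x,t)),\qquad y_1=c_{u,r}(x',t).$$
Let $y_\lambda$, $\lambda\in I$, be the $g$-segment from $y_0$ to $y_1$, and let $F_\lambda=y_\lambda-x'$. Then $F_0=F$, and $F_1$ has no zeros, because detours from $\gamma x'$ to $\gamma^2x'$ miss $x'$. It remains to check that the homotopy $F_\lambda$ is admissible.

On $\p P$ we have $y_0=y_1$. This is clear if $r=0$ or $u\in\p\D^k$. For $t\in\{0,1\}$ it holds because $h_{u,r}$ commutes with $\gamma$. For $r=1$ it holds because $\phi_u$ is an isometry from $g$ to $(\phi_u)_*g$ that commutes with $\gamma$. So $F_\lambda=F_1\neq 0$ on $\p P$.

Next, $y_0$ is within $C$ of $\sigma(x)$. The point $y_1$ is within $R$ of $\sigma(x')$, and $\sigma(x')$ lies within $C$ of $\sigma(x)$ by Fact 1. By Fact 1 again, $y_\lambda$ is within $R+C$ of $\sigma(x)$. So $y_\lambda=x'$ implies $d(x,\sigma(x))\leq R+2C$. Since $\{0\}\times\R^{n-1}$ is a fiber of the vector bundle $Q=\R^n/T$, Lemma 1.2(b) now bounds $|z|$.\eop

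\noindent{\bf Remark.} For the metrics $g'$ and $g''$ we used only that geodesics in $X$ with given endpoints are unique, minimizing, and continuous in the metric and the endpoints. This is true of all metrics without conjugate points. So Proposition 1.4 and Theorem 1 remain true, for our nonpositively curved $g$, with the space of such metrics in place of $\moo(M)$.

\bigskip\bigskip
\noindent{\bf\Large Section 2. Proof of the Main Theorem.}\bigskip

We first place the model of Section 1B in $M$.\medskip

\noindent{\bf Lemma 2.1.} {\it Let $\alpha\subset M$ be an embedded circle in the free homotopy class of $\gamma\neq 1$, and let $V$ be a neighborhood of $\alpha$. For a suitable sign in the definition of $T$, there is a diffeomorphism $X\cong\R^n$ under which $T$ generates $\langle\gamma\rangle$ and the covering projection embeds $N/T$ in $V$.}\medskip

\noindent{\bf Proof.} An axis of $\gamma$ projects to an embedded circle in $Q=X/\langle\gamma\rangle$. The normal exponential map of this circle identifies $Q$ with a vector bundle of rank $n-1$ over the circle, hence with $\R^n/T$ for one of the two signs. The circle $\alpha$ lifts to an embedded circle in $Q$ that is homotopic to the zero section. Since $n\geq4$, the two are ambient isotopic, so we may assume that the lift is the zero section. The covering $Q\ra M$ embeds a neighborhood of it in $V$. Rescale the fibers so that $N/T$ lies in this neighborhood, and pass to universal covers.\eop

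\noindent{\bf Proof of Theorem 1.} By Fact 4 there are pairwise nonconjugate maximal cyclic subgroups $\langle\gamma_1\rangle,\langle\gamma_2\rangle,\dots$ of $\Gamma$. Lemma 2.1 gives, for each $i$, coordinates on $X$ and a copy $N_i\subset M$ of $N/T$. We choose the $N_i$ one at a time so that they are pairwise disjoint. This is possible because a loop can be moved off the cores of finitely many disjoint solid tori by general position, and then radially off the solid tori themselves.

Twisting in $N_i$, and extending by the identity, defines a homomorphism $\cG\ra DIFF(M)$. These homomorphisms commute with one another, so together they induce a homomorphism
$$\Theta_k:\bigoplus_{i=1}^\infty\pi_k(\cG)\ra\pi_k(DIFF(M)).$$

Suppose that $(\xi_1,\xi_2,\dots)$ satisfies the hypothesis of Theorem 1, with $\xi_j=0$ for $j>m$. Represent $\xi_1,\dots,\xi_m$ as in Section 1B. Call the components of the preimage of $N_1\cup\dots\cup N_m$ in $X$ {\it tubes}. They form a locally finite disjoint family. Our representative of $\Theta_k(\xi_1,\xi_2,\dots)$ lifts to a family $\phi_u$ of diffeomorphisms of $X$ that commute with $\Gamma$, preserve each tube, and are the identity outside the tubes.

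Fix $i\leq m$ and use the $i$-th coordinates on $X$. Write $\gamma$ for the generator $T$ of $\langle\gamma_i\rangle$. Then $N$ is one of the tubes, and on it $\phi_u$ is the twist $\theta_u$ associated with $\xi_i$. The stabilizer of any other tube is a maximal cyclic subgroup different from $\langle\gamma\rangle$, because the $\langle\gamma_j\rangle$ are nonconjugate and $\langle\gamma\rangle$ is its own normalizer. So $\langle\gamma\rangle$ permutes the other tubes freely.

We undo $\phi_u$ on these other tubes by the Alexander trick. Each $N_j$ is diffeomorphic to the quotient of $\R\times\D^{n-1}$ by a Euclidean isometry. Fixing one such description for each $j\leq m$ gives every tube a parametrization by $\R\times\D^{n-1}$. By compactness of the $N_j$, these parametrizations are uniformly Lipschitz as maps to $(X,d)$, and in them the Euclidean displacement of $\phi_u$ is uniformly bounded. In such a parametrization, extend $\phi_u$ by the identity outside $\R\times\D^{n-1}$ and put
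$$A_{u,r}(x)=r\,\phi_u(x/r)\quad(0<r\leq 1),\qquad A_{u,0}(x)=x.$$
These are homeomorphisms of the tube that fix its boundary. Their displacement is at most a constant times $r$, so they are continuous in $r$ at $r=0$ as well. Use this formula on one tube from each $\langle\gamma\rangle$-orbit other than $\{N\}$. Extend it to the rest of the orbit so as to commute with $\gamma$, and by the identity elsewhere. We obtain homeomorphisms $A_{u,r}$ of $X$ with uniformly bounded displacement.

The maps $\theta_{u,r}$ also have uniformly bounded displacement, since $N/T$ is compact. Hence $h_{u,r}=A_{u,r}\,\theta_{u,r}$ satisfies conditions (a) and (b) of Section 1C. With $x=(0,z)$, consider
$$F_\lambda=A_{u,\lambda r}\,\theta_{u,r}(c_g(x,t))-A_{u,\lambda r}\,\theta_{u,r}(x),\qquad\lambda\in I.$$
By Lemma 1.2(a) and Proposition 1.1, $F_0$ is admissible and $o(F_0)=\pm\Sigma^{n-4}\xi_i$. By Proposition 1.4, $o(F_1)=0$. Since $A_{u,\lambda r}$ is injective, all the $F_\lambda$ have the same zeros, so they form an admissible homotopy. Therefore $\Sigma^{n-4}\xi_i=0$.\eop

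\noindent{\bf Proof of the Main Theorem and the Corollary.} We recall that $\pi_4(\bS^3)\cong\Z_2$, that $\pi_5(\bS^3)\cong\Z_2$, and that $\pi_{2p}(\bS^3)$ has a subgroup $\Z_p$ for every odd prime $p$. Every iterated suspension is injective on each of these groups of prime order; they are generated by the classes $\eta$, $\eta^2$ and $\alpha_1$ (see \cite[Chapters V and XIII]{Toda}).

For $k=1$ and for $k=2p-4$, Theorem 1 shows that the homomorphism $\pi_k(\Lambda_g)\,\Theta_k$ is injective on the direct sum of the copies of this group. This gives (ii) and (iii).

For (i), let $\phi$ and $\phi'$ represent $\Theta_0(\xi)$ and $\Theta_0(\xi')$, where $\xi,\xi'\in(\Z_2)^\infty$. If $\phi_*g$ and $\phi'_*g$ lie in one connected component, then so do $g$ and $(\phi^{-1}\phi')_*g$. Theorem 1, applied to $\xi'-\xi$, gives $\xi=\xi'$. So there are infinitely many components.

Finally, if $g\in\met^{sec\in J}(M)$, then $\Lambda_g$ takes its values in this subspace, and the Corollary follows.\eop

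\end{document}
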